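\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KN}{\mathbin{\bigcirc\mspace{-15mu}\wedge\mspace{3mu}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Metrics of negative intermediate curvature on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Lohkamp's theorem on negative Ricci curvature to intermediate curvatures. Every closed $n$-manifold has a metric with $\Ric_k<0$ if $n-k\le\sqrt{n/2}-3/2$. It also has a metric in which every tangent $j$-plane has negative scalar curvature if $j\ge\max\{3,1+\log_2(n-1)\}$. The proofs apply a form of Aubin's deformation along products of hyperbolic manifolds.
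\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$, with sectional curvature $K$. The Ricci and scalar curvatures are the last members of two families of partial sums of $K$. On orthonormal vectors, the \emph{$k$-th intermediate Ricci curvature} and the \emph{scalar curvature of a $j$-plane} are
\[
\Ric_k(v;e_1,\dots,e_k)=\sum_{\alpha=1}^kK(v,e_\alpha),\qquad
S_j(e_1,\dots,e_j)=\sum_{\alpha\ne\beta}K(e_\alpha,e_\beta),
\]
where $1\le k\le n-1$ and $2\le j\le n$. We write $\Ric_k<0$ or $S_j<0$ if the inequality holds on all such frames. Positivity of any of these quantities implies positive scalar curvature and so restricts the topology; see \cite{Labbi,RW} for constructions. Negativity is also restrictive at the start of both families: $\Ric_1<0$ and $S_2<0$ mean $K<0$, which forces a closed manifold to be aspherical.

At the other end the restrictions disappear. Aubin \cite{Aubin} constructed metrics of negative scalar curvature on all closed manifolds of dimension at least three, using the deformation $g+d\eta\otimes d\eta$ together with a conformal factor. After the three-dimensional work of Gao and Yau \cite{GY} and of Brooks \cite{Brooks}, Lohkamp \cite{Lohkamp} proved that negative Ricci curvature is unobstructed as well. Aubin's method was later used by Catino \cite{Catino} to make the Weyl tensor small compared with the scalar curvature, and by Branca, Catino and Dameno \cite{BCD} to do the same for the Bach tensor in dimension four.

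These results leave open whether Lohkamp's theorem holds for any $k<n-1$. For $k\le n-2$, and likewise for $j\le n-2$, the Ricci and Weyl tensors have to be controlled at the same time, and each of the theorems above controls only one of them. For compact manifolds with boundary even $K<0$ is unobstructed, by Gromov's $h$-principle \cite{Gromov}; see \cite{WZ} for recent work with prescribed boundary metric. We know of no earlier existence theorem in these ranges of $k$ and $j$ that applies to all closed manifolds.

Our first theorem answers the question affirmatively in high dimensions, with $n-k$ tending to infinity.

\begin{theorem}\label{t-ric}
Let $c\ge2$ and $n\ge2c^2+6c+3$ be integers. Every smooth closed $n$-manifold admits a smooth metric with
\[
\Ric_{n-c}<0 .
\]
In particular, $\Ric_k<0$ has no topological obstruction when $n-k\le\sqrt{n/2}-3/2$.
\end{theorem}

The second theorem holds in all dimensions and bounds the whole curvature operator $\cR_g$ from above. Call a sequence of positive integers $(a_1,\dots,a_s)$ \emph{admissible} if $a_1\le4$ and $a_{i+1}\le a_1+\dots+a_i$ for $1\le i<s$.

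\begin{theorem}\label{t-op}
Let $(a_1,\dots,a_s)$ be admissible with sum $n-1$, and let $\cR_0$ be the curvature operator of $\HH^{a_1}\times\dots\times\HH^{a_s}\times\RR$, where $\HH^1=\RR$. For every $\eps>0$, every smooth closed $n$-manifold $M$ admits a smooth metric $g$ with the following property. At each $p\in M$ there are a number $\mu>0$ and a linear isometry $T_pM\cong\RR^n$ under which
\[
\cR_g\le\mu\,(\cR_0+\eps I).
\]
\end{theorem}

\begin{cor}\label{cor}
Every smooth closed manifold of dimension $n\ge3$ admits a metric for which all of the following hold.
\begin{enumerate}
\item[(i)] $S_j<0$ whenever $\max\{3,1+\log_2(n-1)\}\le j\le n$.
\item[(ii)] The $m$-intermediate curvature of Brendle, Hirsch and Johne \cite{BHJ} is negative for all $2\le m\le n-1$. In particular, the bi-Ricci curvature is negative.
\item[(iii)] If $n=4$ or $n=5$, the isotropic curvature is negative.
\end{enumerate}
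\end{cor}

Aubin's theorem is the case $j=n$ of (i). For $n\le5$, (i) covers every $j\ge3$ and is therefore optimal. Together with Lohkamp's theorem, which is the case $m=1$, (ii) shows that no $m$-intermediate curvature has an obstruction to being negative. The four-dimensional case of (iii) goes back to Seshadri \cite{Seshadri}. We do not determine the exact thresholds for $k$ and $j$ in general. For instance, our results do not decide whether $\Ric_2<0$ is unobstructed for $n\ge4$, and Theorem \ref{t-ric} reaches $\Ric_{n-2}<0$ only for $n\ge23$.

The idea of the proof is as follows. A steep conformal factor built from a Morse function makes the curvature almost nonpositive away from the critical points. This device is well known (see for example \cite{Yuan}), and it fails at critical points of high index (compare \cite{FG}). We replace each such point by a critical \emph{manifold} $Z$, a product of closed hyperbolic manifolds. We then stretch the directions normal to $Z$. In \cite{Aubin,Catino,BCD} the stretching is normal to small geodesic spheres, and it produces negative total scalar curvature while a conformally covariant tensor stays under control. Here it lets the intrinsic curvature of $Z$ dominate at every point near $Z$. This proves Theorem \ref{t-op}. For Theorem \ref{t-ric} we also rescale the factors of $Z$ independently of each other, which makes the normal directions negatively curved. The algebraic estimates needed for this are postponed to Section \ref{s-est}.

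\section{Intermediate curvatures and conformal changes}

We regard $\cR_g$ as a quadratic form on $\Lambda^2TM$, with $\cR_g(v\wedge w)=K(v,w)$ for orthonormal $v,w$. The form $I$ is the squared norm on $\Lambda^2TM$. The Kulkarni--Nomizu product is normalized by
\[
(h\KN h')(v\wedge w)=h(v,v)h'(w,w)+h(w,w)h'(v,v)-2h(v,w)h'(v,w).
\]
Thus $h\ge0$ implies $h\KN g\ge0$. For a covector $\xi$ we write $\xi^2=\xi\otimes\xi$ and set
\[
P_\xi=|\xi|^2I-\xi^2\KN g .
\]
This is $|\xi|^2$ times the orthogonal projection onto $\Lambda^2(\ker\xi)$, so $P_\xi\ge0$. If orthonormal frames are identified by rescaling, the formula for a conformal change reads
\begin{equation}\label{conf}
e^{2u}\,\cR_{e^{2u}g}=\cR_g-\nabla^2u\KN g-P_{du}.
\end{equation}

Fix $k\ge2$ and put $c=n-k$. A \emph{flag} is a pair $(v,E)$ consisting of a unit vector $v$ and a $k$-dimensional subspace $E\subset v^\perp$. For a quadratic form $\mathcal A$ on $\Lambda^2$, let
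\[
\mathcal A(v,E)=\sum_{\alpha=1}^k\mathcal A(v\wedge e_\alpha),
\]
where $(e_\alpha)$ is any orthonormal basis of $E$. Then $\Ric_k<0$ means that $\cR_g(v,E)<0$ for all flags. Every subspace $T$ of the tangent space satisfies
\begin{equation}\label{dim}
\dim(E\cap T)\ge\dim T-c.
\end{equation}
For $\xi\ne0$, we have $P_\xi(v\wedge e)=0$ exactly when the vector dual to $\xi$ lies in the span of $v$ and $e$. Since $k\ge2$, it follows that
\begin{equation}\label{kerP}
P_\xi(v,E)=0\quad\Longleftrightarrow\quad v\text{ is parallel to }\xi .
\end{equation}

\begin{lemma}\label{l-compact}
Let $F$ and $G$ be continuous functions on a compact space. Suppose that $G\ge0$, and that $F>0$ on $\{G=0\}$. Then there is $\mu>0$ such that $F+LG\ge\mu$ for all large $L$.
\end{lemma}

\begin{proof}
Choose $\mu>0$ with $F>\mu$ on $\{G=0\}$. On the compact set $\{F\le\mu\}$, the function $G$ has a positive lower bound.
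\end{proof}

\section{Aubin's deformation along a product}\label{s-def}

Let $Z=N_1\times\dots\times N_s$, where each $(N_i,g_i)$ is a closed hyperbolic manifold or a circle. We allow $s=0$, in which case $Z$ is a point. A \emph{tube} in $(M,g)$ is an open set $Z\times D$, with $D\subset\RR^d$ a ball centered at $0$, on which
\[
g=g_D+g_1+\dots+g_s,\qquad g_D\text{ Euclidean}.
\]
We write $v_i$ for the component of a vector $v$ in $TN_i$. The curvature operator of $N_i$ is then given by $\cR_i(v\wedge w)=-|v_i\wedge w_i|^2$, so $\cR_i\le0$.

Let $V$ be a function on $M$ which, on the tube, depends only on $z\in D$. Let $W_1,\dots,W_s$ be functions of $z$ that vanish near $\partial D$. For $L>0$ define
\begin{equation}\label{gL}
g_L=e^{2LV}\Big(g_D+\sum_ie^{2LW_i}g_i\Big)\ \text{ on the tube},\qquad g_L=e^{2LV}g\ \text{ elsewhere}.
\end{equation}
If $d=1$ and all the $W_i$ are equal to one function $W$, then on $\{W<0\}$ we have
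\[
g_L=e^{2L(V+W)}\,(g+d\eta\otimes d\eta),\qquad \eta'=\sqrt{e^{-2LW}-1}.
\]
So \eqref{gL} generalizes the deformation used in \cite{Aubin,Catino,BCD}.

Multiplying $TD$ by $e^{-LV}$ and $TN_i$ by $e^{-L(V+W_i)}$ gives an isometry from $(T_pM,g)$ to $(T_pM,g_L)$. Let $\hR_L$ be the pullback of $e^{2LV}\cR_{g_L}$ by this isometry. From now on, norms and Hessians refer to $g$ unless stated otherwise, and
\[
\xi=dV,\qquad \zeta_i=dW_i .
\]

\begin{lemma}\label{l-curv}
On the tube,
\begin{equation}\label{main}
\hR_L=\sum_ie^{-2LW_i}\cR_i-L\,\cH-L^2\cQ,\qquad
\cH=\nabla^2V\KN g+\sum_i\nabla^2W_i\KN g_i .
\end{equation}
The form $\cQ$ depends only on $\xi,\zeta_1,\dots,\zeta_s$. It is block diagonal, with the following blocks:
\begin{itemize}
\item $\cQ=P_\xi$ on $\Lambda^2TD$;
\item $\cQ=H_i\otimes g_i$ on $TD\wedge TN_i$, where
$H_i=\zeta_i^2+\langle\zeta_i,\xi\rangle g_D+\big(|\xi|^2g_D-\xi^2\big)$;
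\item $\cQ=\langle\xi+\zeta_i,\xi+\zeta_j\rangle I$ on $TN_i\wedge TN_j$, for $i\le j$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $u=LV$ and $u_i=L(V+W_i)$. The metric $g_L$ is a multiply warped product over $(D,\tilde g)$, where $\tilde g=e^{2u}g_D$, with warping functions $e^{u_i}$. By the standard formulas for warped products, its curvature operator is block diagonal. It equals $\cR_{\tilde g}$ on $\Lambda^2TD$. On $TD\wedge TN_i$ it is given by $-e^{-u_i}\widetilde\nabla^2e^{u_i}$. On $TN_i\wedge TN_j$ it is $-\langle du_i,du_j\rangle_{\tilde g}\,I$, plus $e^{-2u_i}\cR_i$ if $i=j$. Now apply \eqref{conf} to $\tilde g$, and use
\begin{align*}
e^{-u_i}\widetilde\nabla^2e^{u_i}
&=\nabla^2u_i+du_i^2-du_i\otimes du-du\otimes du_i+\langle du_i,du\rangle g_D\\
&=L\nabla^2(V+W_i)+L^2H_i .\qedhere
\end{align*}
\end{proof}

If all the $\zeta_i$ vanish at a point, then $\cQ=P_\xi$ there. Outside the tube we set $\cH=\nabla^2V\KN g$ and $\cQ=P_\xi$. Then $\cH$ and $\cQ$ are continuous and independent of $L$. By \eqref{conf}, formula \eqref{main} holds outside the tube with $\cR_g$ as its first term. Since $\cR_i\le0$, there is a constant $C$ independent of $L$ such that
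\begin{equation}\label{upper}
\hR_L\le CI-L\,\cH-L^2\cQ
\end{equation}
everywhere. The same construction applies to several disjoint tubes.

\section{Functions with hyperbolic critical manifolds}

We say that a closed manifold $Z$ \emph{embeds in codimension $b$} if $Z\times\RR^b$ embeds in $\RR^{\dim Z+b}$. This property is inherited by all larger $b$.

\begin{lemma}\label{l-emb}
\begin{enumerate}
\item[(a)] For $a=2,3,4$, some closed hyperbolic $a$-manifold embeds in codimension $1$.
\item[(b)] For every $a\ge2$, some closed hyperbolic $a$-manifold embeds in codimension $a+1$.
\item[(c)] If $Z$ embeds in codimension $b$ and $N$ embeds in codimension $\dim Z+b$, then $N\times Z$ embeds in codimension $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use the classical construction of hyperbolic manifolds by reflection. Let $X_0\subset\HH^a$ be a compact right-angled polytope: a pentagon, a dodecahedron or a $120$-cell. Denote its facets by $F_1,\dots,F_r$. Let $X_i$ be the double of $X_{i-1}$ along the union $G_i$ of all copies of $F_i$. Each $X_i$ is a hyperbolic manifold with totally geodesic faces meeting at right angles, and $X_r$ is closed. Since $X_0\times\RR$ embeds in $\RR^{a+1}$, it suffices to embed $X_i\times\RR$ in $X_{i-1}\times\RR$.

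Normal geodesics identify a neighborhood of $G_i$ in $X_i$ with $G_i\times(-\delta,\delta)$. Choose a smoothly embedded curve $(\alpha,\beta)\colon(-\delta,\delta)\to(0,\delta)\times[-1,1]$ that equals $(|t|,\operatorname{sign}t)$ for $|t|\ge\delta/2$. Send $(q,t)$ to $((q,\alpha(t)),\beta(t))\in X_{i-1}\times\RR$, and send the rest of the two halves of $X_i$ to $X_{i-1}\times\{\pm1\}$. This embeds $X_i$ as a two-sided hypersurface orthogonal to the remaining faces. Its normal exponential map provides the required product neighborhood.

(b) Closed hyperbolic manifolds exist in every dimension \cite{Borel}. By a theorem of Deligne and Sullivan \cite{DS,Sullivan}, each of them has a stably parallelizable finite cover $N$. Embed $N$ in $\RR^{2a+1}$. The normal bundle is stably trivial and its rank exceeds $\dim N$, so it is trivial.

(c) We have $N\times Z\times\RR^b\subset N\times\RR^{\dim Z+b}\subset\RR^{\dim N+\dim Z+b}$.
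\end{proof}

\begin{lemma}\label{l-morse}
Let $M$ be a closed $n$-manifold and let $2\le\lambda_0\le n$. For each $\lambda_0\le\lambda\le n$, let $Z_\lambda$ be a closed connected manifold that embeds in codimension $b_\lambda=\lambda-\dim Z_\lambda\ge1$. Then there is $f\in C^\infty(M)$ whose critical set has finitely many components, lying on distinct levels. Each component is either a nondegenerate critical point of index less than $\lambda_0$, or a copy of some $Z_\lambda$ with a neighborhood $Z_\lambda\times D$ on which
\[
f=\mathrm{const}-|x|^2+|y|^2,\qquad z=(x,y)\in D\subset\RR^{b_\lambda}\times\RR^{n-\lambda}.
\]
\end{lemma}

\begin{proof}
Fix $\lambda\ge\lambda_0$, and embed $T=Z_\lambda\times\{|x|\le1\}$ in the interior of the closed unit ball $B\subset\RR^\lambda$. Every component of the cobordism $X=B\setminus\operatorname{int}T$ meets $\partial T$, because $B$ is connected. So $H_0(X,\partial T)=0$, and the interior local maxima of a Morse function on $X$ can be cancelled \cite[Theorem 8.1]{Milnor}. We obtain a Morse function $X\to[-1,0]$ with regular levels $\partial B$ at $-1$ and $\partial T$ at $0$, and with no critical point of index $\lambda$. After an adjustment in collars, it extends to a smooth function $h$ on $\RR^\lambda$ with $h(p)=-|p|^2$ outside $B$ and $h=1-|x|^2$ on $T$.

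Now take a Morse function $f$ on $M$. Near a critical point of index $\lambda$, write $f=\mathrm{const}-|p|^2+|y|^2$ with $p\in\RR^\lambda$. Let $\chi(y)$ be a cutoff function with small support, equal to $1$ near $0$. Replace $f$ by
\[
f+\tau^2\chi(y)\big(h(p/\tau)+|p/\tau|^2\big).
\]
For small $\tau>0$ the change is supported in the chart. The $y$-derivative of the new function is $2y+O(\tau^2)\,d\chi$, which vanishes only at $y=0$. Near $y=0$ the new function is $\mathrm{const}+\tau^2h(p/\tau)+|y|^2$. Thus the critical point has been replaced by a copy of $Z_\lambda$ of the required form and by nondegenerate critical points of index less than $\lambda$.

Do this for $\lambda=n,n-1,\dots,\lambda_0$ in turn. Finally, separate the critical values by adding small functions that are locally constant near the critical set.
\end{proof}

\section{Proof of Theorem \ref{t-op}}

\subsection*{Step 1}
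For $2\le\lambda\le n$, truncate $(a_1,\dots,a_s)$ to a sequence $(a_1,\dots,a_{t-1},a_t')$ with $1\le a_t'\le a_t$ and with sum $\lambda-1$. The truncated sequence is still admissible. By Lemma \ref{l-emb}, there is a product $Z_\lambda$ of closed hyperbolic manifolds of these dimensions that embeds in codimension $1$. Here a factor of dimension one is a circle.

Let $f$ be given by Lemma \ref{l-morse} with $\lambda_0=2$, and regard its critical points of index $0$ and $1$ as critical manifolds with $Z$ a point. After rescaling $x$ and $y$, we choose a metric $g$ for which the critical manifolds have disjoint tubes $Z\times D$ with
\[
f=\mathrm{const}+\tfrac12\big(|y|^2-\eps x^2\big),\qquad g_D=dx^2+dy^2 .
\]
The variable $x$ is one-dimensional, and it is absent at critical points of index $0$.

We use the metric \eqref{gL} with $V=f$ and with $W_i=-\delta\chi(z)$ for all $i$. Here $\delta>0$, and $\chi\in C_c^\infty(D)$ equals $1$ on an open ball $B$ around $0$.

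\subsection*{Step 2}
On the complement of the sets $Z\times B$, the norm $|\xi|$ has a positive lower bound. Since $\cQ$ depends continuously on the $\zeta_i$, we can fix $\delta$ so small that $\cQ\ge P_\xi-\frac\eps2|\xi|^2I$ there. Identify $T_pM$ with $\RR^n$ so that $\xi$ points along the last factor $\RR$. Then $-P_\xi\le|\xi|^2\cR_0$, and \eqref{upper} gives
\[
\hR_L\le L^2|\xi|^2(\cR_0+\eps I)
\]
on this complement, for all large $L$.

\subsection*{Step 3}
On $Z\times B$ we have $W_i=-\delta$ and $\cQ=P_\xi\ge0$. As soon as $e^{2L\delta}\ge L$, formula \eqref{main} gives
\[
\hR_L\le L\Big(\sum_i\cR_i-dy^2\KN g+\eps\,dx^2\KN g\Big).
\]
At a critical point of index $0$ the right side is $-2LI\le L\cR_0$.

In the other cases, identify $\partial_x$ with the last factor of $\RR^n=\RR^{a_1}\oplus\dots\oplus\RR^{a_s}\oplus\RR$. Place each $TN_i$ in $\RR^{a_i}$, and fill the remaining directions with the $y$-axes. All the forms involved are diagonal on coordinate planes. A coordinate plane in $\RR^{a_i}$ either lies in $TN_i$ or contains a $y$-axis. Hence $\sum_i\cR_i-dy^2\KN g$ is at most $-1$ on such a plane, and it is at most $0$ on all other coordinate planes. This says that it is bounded above by $\cR_0$. Since $dx^2\KN g\le I$, we conclude that
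\[
\hR_L\le L(\cR_0+\eps I).
\]
So $g_L$ has the required property for large $L$.\hfill$\square$

\begin{proof}[Proof of Corollary \ref{cor}]
Every integer $q$ with $2\le q\le2^{s+1}$ is the sum of an admissible sequence of length at most $s$ whose terms are all at least $2$. Indeed, for $q\le4$ take $(q)$. For $q\ge5$, append $\lfloor q/2\rfloor$ to a sequence with sum $\lceil q/2\rceil$. Apply this to $q=n-1$, with $s\ge1$ as small as possible.

Each quantity in the corollary is a sum of values of $\cR_g$ on bivectors that range over a compact family. By Theorem \ref{t-op} with $\eps$ small, it suffices to show that the same sum is negative for $\cR_0$. As $\cR_0\le0$, we only have to exclude that it vanishes.

(i) The hypothesis on $j$ gives $s\le j-2$. If $\cR_0$ vanishes on all planes in a subspace $T$, then the projection of $T$ to each $\RR^{a_i}$ has rank at most one. Hence $\dim T\le s+1<j$.

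(ii) The $m$-intermediate curvature of an orthonormal basis is $\sum_{\alpha\le m}\sum_{\beta>\alpha}K(e_\alpha,e_\beta)$. If it vanishes for $\cR_0$ and $m\ge2$, then $e_1$ and $e_2$ both lie in the kernel of the Ricci tensor of $\cR_0$. This kernel is one-dimensional, since all $a_i\ge2$.

(iii) The isotropic curvature is $\cR(e_1\wedge e_3-e_2\wedge e_4)+\cR(e_1\wedge e_4+e_2\wedge e_3)$. For $n\le5$ we have $s=1$, so the kernel of $\cR_0$ consists of decomposable bivectors. The bivector $e_1\wedge e_3-e_2\wedge e_4$ is not decomposable.
\end{proof}

\section{Proof of Theorem \ref{t-ric}}\label{s-ric}

Throughout this section $k=n-c$.

\subsection*{Step 1}
We first choose the critical manifolds. Put $d=2c+1$ and write $n-d=(c+1)s+r$ with $0\le r\le c$. The hypothesis on $n$ says that $s\ge d+1$; in particular $s\ge6$. Choose $N_1,\dots,N_s$ as in Lemma \ref{l-emb}(b), with $\dim N_i=c+1$ for $i<s$ and $\dim N_s=c+1+r$. By Lemma \ref{l-emb}(c), the product $Z=N_1\times\dots\times N_s$ embeds in codimension $c+2$. Note that $\dim Z+c+2=k+1$.

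Let $J_1=\{1,\dots,\lceil s/2\rceil\}$, let $J_2$ be the set of remaining indices, and put $m_\alpha=\sum_{i\in J_\alpha}\dim N_i$. Then $m_1,m_2\ge3(c+1)$ and $|m_1-m_2|\le c+1$. It follows that
\begin{equation}\label{balance}
3(m_2-c)>m_1,\qquad 3(m_1-c)>m_2 .
\end{equation}

Let $f$ be given by Lemma \ref{l-morse} with $\lambda_0=k+1$ and $Z_\lambda=Z$. Call a regular sublevel set $M_t=\{f\le t\}$ \emph{good} if it carries a metric with $\Ric_k<0$ whose boundary is strictly convex, meaning that $\nabla^2f>0$ on $T\partial M_t$. The empty set is good. We will prove that if $M_{t_0}$ is good, then so is a sublevel set just above the next critical value. The theorem follows after finitely many such steps.

Subtract a constant from $f$ and multiply it by a large positive number. We may then assume that $t_0<-2$ and that $0$ is the only critical value in $[t_0,1]$. Our goal is to show that $M_1$ is good. Extend the given metric on $M_{t_0}$ to a metric $g$ on $M$ as follows.

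If the critical set at level $0$ is a point, we make $g$ Euclidean near it, in coordinates for which $f=\frac12|y|^2-\frac1{8k}|x|^2$. The index is at most $k$, so for every flag the space $\RR v\oplus E$ contains a unit vector in the $y$-directions. Hence, near this point,
\begin{equation}\label{lowindex}
(\nabla^2f\KN g)(v,E)=k\,\nabla^2f(v,v)+\tr_E\nabla^2f\ge1-\frac{2k}{4k}>0 .
\end{equation}

If the critical set at level $0$ is a copy of $Z$, we arrange that it has a tube $Z\times D$, with $D=\{|z|<2\}\subset\RR^d$, on which $f=\frac12(|y|^2-|x|^2)$. This is possible because the factor multiplying $f$ was large. Set
\[
\theta=|x|^2|y|^2,\qquad O=\{z\in D:\ -1<f\le1,\ \theta<1\}.
\]
Then $\langle d\theta,df\rangle=0$. Since $|z|^4=4f^2+4\theta\le8$ on $O$, the closure of $O$ is a compact subset of $D$.

Let $Y=\{t_0\le f\le1\}$ in the first case, and $Y=\{t_0\le f\le1\}\setminus(Z\times O)$ in the second. In both cases $Y$ is compact.

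\subsection*{Step 2}
We now choose $V$. Fix $t_-<t_0$ such that $df\ne0$ and $\nabla^2f>0$ on $\ker df$ throughout $\{t_-\le f\le t_0\}$. For $A>0$, define $V=\phi(f)$ by
\[
\phi=0\ \text{ on }(-\infty,t_-],\qquad \phi'(t)=\exp\Big(At-\frac1{t-t_-}\Big)\ \text{ for }t>t_- .
\]
Since $\phi''\ge A\phi'$, we have $\nabla^2V\ge\phi'(f)\,(\nabla^2f+A\,df^2)$. We fix $A$ so large that
\begin{gather}
\nabla^2V\ge0\quad\text{on }M_{t_0},\label{V1}\\
(\nabla^2V\KN g)(v,E)>0\quad\text{for all flags over $Y$ with }P_\xi(v,E)=0 .\label{V2}
\end{gather}
Condition \eqref{V1} can be achieved by the choice of $t_-$. Near an isolated critical point, \eqref{V2} follows from \eqref{lowindex}. On the rest of $Y$, the norm $|df|$ is bounded below. There, by \eqref{kerP}, the flags in question have $v$ parallel to $df$, so that $(df^2\KN g)(v,E)=k|df|^2$. This gives \eqref{V2} for large $A$.

\subsection*{Step 3}
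Suppose that the critical set at level $0$ is a copy of $Z$. We construct smooth functions $W_1,\dots,W_s$ on $D\cap\{f\le1\}$, and a closed ball $B\subset O$ centered at $0$, with these properties:
\begin{enumerate}
\item[(W1)] the $W_i$ vanish to infinite order outside $O$;
\item[(W2)] over $O\setminus\operatorname{int}B$, we have $\cQ(v,E)>0$ for all flags;
\item[(W3)] over $B$, we have $W_i<0$, and $\cQ(v,E)>0$ for all flags with $v\in TD$;
\item[(W4)] $\langle\zeta_i,\xi\rangle\ge0$ on $\{f=1\}$.
\end{enumerate}
The difficulty is that the $W_i$ must become negative, whereas (W2) prevents them from decreasing all at once along the gradient of $V$. We therefore lower the two groups $J_1$ and $J_2$ one after the other. This is an elementary instance of convex integration \cite{Gromov}.

Choose smooth functions $\rho_0,\rho_1,\rho_2\colon\RR\to[0,1]$ supported in $[0,1]$. We require that $\rho_1$ and $\rho_2$ have disjoint supports, that $\rho_0=1$ on these supports, and that $\int\rho_1=\int\rho_2=\frac25$. Choose smooth functions $\chi_0,\chi_1\colon[0,\infty)\to[0,1]$ supported in $[0,\frac12]$, with $\chi_1=1$ near $0$ and $\chi_0=1$ on the support of $\chi_1$. For $i\in J_\alpha$ put
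\[
\sigma_i(t,\theta)=\tfrac12\rho_0(t)\chi_0(\theta)-\tfrac75\rho_\alpha(t)\chi_1(\theta),\qquad
\omega_i(t,\theta)=\int_{-\infty}^t\sigma_i(t',\theta)\,dt'.
\]
At each $(t,\theta)$, at least one of the following holds:
\begin{enumerate}
\item[($*$)] all the $\sigma_i$ are nonnegative;
\item[($**$)] $\sigma_i=\frac12$ on one group, and on the other group the $\sigma_i$ have a common value in $[-\frac9{10},\frac12]$.
\end{enumerate}
For $t\ge1$, all the $\omega_i$ equal one function of $\theta$. Near $\theta=0$ this function is a constant, at most $\frac12-\frac{14}{25}=-\frac3{50}$.

Let $V_*=\phi(-\frac12)$, and let $\tau>0$ satisfy $V_*+\tau<\phi(-\frac14)$. Choose a smooth function $\chi\ge0$ that equals $1$ on $[0,\frac12]$ and is positive exactly on $[0,1)$. Choose a smooth function $\gamma$ that vanishes on $(-\infty,\phi(-1)]$, has $\gamma'>0$ on $(\phi(-1),\infty)$, and satisfies
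\[
\gamma'\le\tau\ \text{ on }[V_*,V_*+\tau],\qquad \gamma'=k\ \text{ near }\phi(0),\qquad \gamma(\phi(0))<\tfrac3{50}\tau .
\]
These conditions are compatible, because the interval on which $\gamma'=k$ may be arbitrarily short. Define
\[
W_i^0=\tau\,\omega_i\Big(\frac{V-V_*}\tau,\theta\Big)+\gamma(V)\chi(\theta).
\]
These functions satisfy (W1). We claim that, for small $\tau$, they give $\cQ(v,E)>0$ for all flags over $O\setminus\{0\}$. Let $\Sigma=\{V_*\le V\le V_*+\tau,\ \theta\le\frac12\}$.

Outside $\Sigma$, the functions $W_i^0$ coincide and $\langle dW^0_i,\xi\rangle=\gamma'(V)\chi(\theta)|\xi|^2$. This proves (W4). It also proves the claim on $O\setminus(\Sigma\cup\{0\})$, by Lemma \ref{l-est}(a) below.

On $\Sigma$, the norm $|\xi|$ lies between two positive constants independent of $\tau$, and
\[
dW_i^0=(\sigma_i+\gamma')\,\xi+\tau\,\partial_\theta\omega_i\,d\theta,\qquad \langle d\theta,\xi\rangle=0 .
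\]
In case ($*$) we get $\langle dW_i^0,\xi\rangle>0$ and $\langle\xi+dW_i^0,\xi+dW_j^0\rangle\ge|\xi|^2-O(\tau^2)$. So Lemma \ref{l-est}(a) applies when $\tau$ is small. In case ($**$) we have $dW_i^0=\sigma_i\xi+O(\tau)$. The data $(\xi,\sigma_1\xi,\dots,\sigma_s\xi)$ range over a compact set independent of $\tau$, on which $\cQ(v,E)>0$ by Lemma \ref{l-est}(b). By continuity the claim holds for small $\tau$, which we now fix.

Near $0$ we have $W_i^0=kV+\mathrm{const}$, and $W_i^0(0)<0$. Choose $B$ so small that the concentric ball $2B$ lies in $O\cap\{f<1\}$ and that $W_i^0=kV+\mathrm{const}<0$ on $2B$. Since $s\ge d+1$, the space $\RR^d$ embeds isometrically in the hyperplane of $\RR^s$ on which the coordinates sum to zero. The coordinates restrict to linear functions $\ell_1,\dots,\ell_s$ on $\RR^d$ with
\begin{equation}\label{ell}
\sum_i\ell_i=0,\qquad \sum_i\ell_i^2=g_D,\qquad |\ell_i|\le1 .
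\end{equation}
Let $\psi$ be a cutoff function supported in $2B$ and equal to $1$ near $B$, and set
\[
W_i=W_i^0+\delta\,\psi\,\ell_i .
\]
Properties (W1) and (W4) are unaffected. For small $\delta>0$, the inequality $\cQ(v,E)>0$ persists over the compact set $2B\setminus\operatorname{int}B$, which gives (W2). Also $W_i<0$ on $B$ for small $\delta$. Finally $\zeta_i=k\xi+\delta\ell_i$ on $B$, so the rest of (W3) is Lemma \ref{l-est}(c).

\subsection*{Step 4}
Consider the metric $g_L$ of \eqref{gL} on $M_1$. If the critical set at level $0$ is a point, this is just $e^{2LV}g$, and the sets $Z\times O$ and $Z\times B$ below are understood to be empty. We check that $\hR_L(v,E)<0$ for large $L$ on three regions.

On $M_{t_0}$, formulas \eqref{conf} and \eqref{V1} give $\hR_L\le\cR_g$. So the inequality holds there for all $L$.

Next consider the compact set $\{t_0\le f\le1\}\setminus(Z\times\operatorname{int}B)$. By (W1), at points of $Y$ we have $\cQ=P_\xi$ and $\cH=\nabla^2V\KN g$. At the other points, $\cQ(v,E)>0$ by (W2). Thus $\cQ(v,E)\ge0$ for all flags, and $\cH(v,E)>0$ whenever $\cQ(v,E)=0$, by \eqref{V2}. Lemma \ref{l-compact} and \eqref{upper} give a constant $\mu>0$ such that, for large $L$,
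\[
\hR_L(v,E)\le kC-\mu L<0 .
\]

It remains to consider $Z\times B$. By \eqref{dim}, the space $E$ contains a unit vector $e\in TN_i$. This vector is orthogonal to $v_i$, so
\[
\cR_i(v,E)\le\cR_i(v\wedge e)=-|v_i|^2 .
\]
By (W3), there is $w>0$ with $W_i\le-w$ on $B$ for all $i$. Formula \eqref{main} now gives
\[
L^{-2}\,\hR_L(v,E)\le-\Big(\cQ(v,E)+\frac{e^{2Lw}}{L^2}\sum_i|v_i|^2\Big)+O(L^{-1}).
\]
By (W3), $\cQ(v,E)>0$ whenever $\sum_i|v_i|^2=0$. Since $e^{2Lw}/L^2\to\infty$, Lemma \ref{l-compact} shows that the right side is negative for large $L$.

\subsection*{Step 5}
Finally, we check that $\partial M_1$ is strictly convex. Outside the tube, the $g_L$-Hessian of $f$, restricted to $\ker df$, equals
\[
\nabla^2f+L\langle\xi,df\rangle\,g .
\]
On the tube it is block diagonal. It is given by the same expression on $TD\cap\ker df$, and by
\[
L\langle\xi+\zeta_i,df\rangle\,e^{2LW_i}g_i
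\]
on $TN_i$. On $\partial M_1$ we have $\xi=\phi'(1)\,df\ne0$. By (W4), all these forms are positive definite for large $L$. Hence $M_1$ is good, and Theorem \ref{t-ric} is proved.\hfill$\square$

\begin{rem}
The logarithm in Corollary \ref{cor} and the square root in Theorem \ref{t-ric} both come from the codimension $a+1$ in Lemma \ref{l-emb}(b). Closed hyperbolic manifolds that embed in smaller codimension would improve both ranges.
\end{rem}

\section{Estimates on the leading term}\label{s-est}

This section proves the three facts about $\cQ$ used in Step 3 of Section \ref{s-ric}. They are statements of linear algebra on $TD\oplus TN_1\oplus\dots\oplus TN_s$. Recall that $\dim N_i\ge c+1$, so that $E\cap TN_i\ne0$ for every flag $(v,E)$ and every $i$, by \eqref{dim}.

\begin{lemma}\label{l-est}
\begin{enumerate}
\item[(a)] Suppose that $\langle\zeta_i,\xi\rangle>0$ and $\langle\xi+\zeta_i,\xi+\zeta_j\rangle>0$ for all $i,j$. Then $\cQ(v,E)>0$ for all flags.
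\item[(b)] Suppose that $\xi\ne0$, that $\zeta_i=\frac12\xi$ on one of the groups $J_1,J_2$, and that $\zeta_i=\sigma\xi$ on the other, where $-\frac9{10}\le\sigma\le\frac12$. Then $\cQ(v,E)>0$ for all flags.
\item[(c)] Suppose that $\zeta_i=k\xi+\delta\ell_i$ for all $i$, where $\delta>0$ and the $\ell_i$ satisfy \eqref{ell}. Then $\cQ(v,E)\ge\frac34\delta^2$ for all flags with $v\in TD$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $H_i\ge\langle\zeta_i,\xi\rangle g_D>0$. So $\cQ\ge0$, and its kernel lies in $\Lambda^2TD$. For a unit vector $e\in E\cap TN_1$, the bivector $v\wedge e$ does not lie in $\Lambda^2TD$. Hence $\cQ(v,E)\ge\cQ(v\wedge e)>0$.

(b) By homogeneity and the symmetry of \eqref{balance}, we may assume that $|\xi|=1$ and that $\zeta_i=\frac12\xi$ on $J_2$. Put $q=1+\sigma\in[\frac1{10},\frac32]$. Let $\nu$ be the vector dual to $\xi$, let $T_0=TD\cap\ker\xi$, and let $T_\alpha=\bigoplus_{i\in J_\alpha}TN_i$ for $\alpha=1,2$. By Lemma \ref{l-curv}, $\cQ$ is block diagonal, and on the wedge product of two of these spaces it is the following multiple of $I$:
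\[
\begin{array}{c|ccc}
 & T_0 & T_1 & T_2\\ \hline
\RR\nu & 0 & q(q-1) & 3/4\\
T_0 & 1 & q & 3/2\\
T_1 & q & q^2 & 3q/2\\
T_2 & 3/2 & 3q/2 & 9/4
\end{array}
\]
Only the entry $q(q-1)$ can be negative. Let $\cQ_+\ge0$ be the form obtained by replacing this entry with $0$, and let $\Pi$ be the orthogonal projection onto $\nu\wedge T_1$. Then
\[
\cQ\ge\cQ_+-\kappa\,\Pi,\qquad \kappa=\max\{0,q(1-q)\}\le\min\{\tfrac14,q\}.
\]
Write $v=t\nu+w_0+w_1+w_2$ with $w_\alpha\in T_\alpha$. Summing $\Pi(v\wedge e)$ over an orthonormal basis of the whole tangent space, we find
\[
\Pi(v,E)\le m_1t^2+|w_1|^2 .
\]
By \eqref{dim}, the space $E\cap T_2$ contains $m_2-c$ orthonormal vectors. Each such vector $e$ is orthogonal to $w_2$, so
\[
\cQ_+(v\wedge e)=\tfrac34t^2+\tfrac32|w_0|^2+\tfrac32q|w_1|^2+\tfrac94|w_2|^2 .
\]
Therefore
\[
\cQ(v,E)\ge\frac{3(m_2-c)-m_1}4\,t^2+\Big(\frac32(m_2-c)-1\Big)q|w_1|^2+(m_2-c)\Big(\frac32|w_0|^2+\frac94|w_2|^2\Big).
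\]
All the coefficients are positive, by \eqref{balance}.

(c) Let $n_i$ be the trace over $E$ of the orthogonal projection onto $TN_i$. Then $n_i\ge1$ and $\sum_in_i\le k$. For $v\in TD$, Lemma \ref{l-curv} and $P_\xi\ge0$ give
\[
\cQ(v,E)\ge\sum_in_iH_i(v,v)\ge\sum_in_i\big(\zeta_i(v)^2+\langle\zeta_i,\xi\rangle\big).
\]
By \eqref{ell},
\[
\sum_i\zeta_i(v)^2=sk^2\xi(v)^2+\delta^2\ge\delta^2,\qquad
\langle\zeta_i,\xi\rangle\ge k|\xi|^2-\delta|\xi|\ge-\frac{\delta^2}{4k}.
\]
Hence $\cQ(v,E)\ge\delta^2-\frac14\delta^2$.
\end{proof}

\end{document}
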